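\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\osp}{OSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\hl}{\hat\ell}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\sm}[9]{\left(\begin{array}{cc|c}#1&#2&#3\\#4&#5&#6\\\hline#7&#8&#9\end{array}\right)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{McShane Identities and Volumes for Super Teichm\"uller Spaces}
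\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We assemble flat $\osp(1|2)$-connections on a bordered surface from the holonomy matrices of Musiker--Ovenhouse--Zhang, and bound their nilpotent parts uniformly over moduli space. With these bounds we prove the super McShane identity of Stanford--Witten for every genus and spin structure, and show that it can be integrated term by term. We deduce that the even and odd components of the moduli space of super Riemann surfaces have the same super Weil--Petersson volume. This was predicted by Stanford--Witten and posed as a problem by Norbury. We also prove the corresponding equality for Norbury's $\Theta$-classes in the Chow ring.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength{\parindent}{0em}
\setlength{\parskip}{0.5em}

\section*{Introduction}

Mirzakhani \cite{mir07} computed the Weil--Petersson volumes of moduli spaces by integrating a McShane identity. Stanford and Witten \cite{sw} proposed the same method for super Riemann surfaces, where the structure group is $\osp(1|2)$. They obtained a recursion for super volumes, and predicted from a matrix model that even and odd spin structures contribute equally. Their derivation is heuristic in two places. The identity is an infinite sum in a Grassmann algebra, where there is no positivity to force convergence. Moreover, a Berezin integral over a non-compact space acquires boundary terms under changes of coordinates, and the method uses different coordinates for each term of the sum.

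Parts of this picture have since been proved. Huang, Penner and Zeitlin \cite{hpz} established the identity for the once-punctured torus. Norbury \cite{nor20} replaced the Berezin integral by the integral of an Euler form and expressed this as an intersection number. He proved the recursion for the sum of the even and odd contributions by algebraic geometry (see also \cite{cgg}, and \cite{an} for Ramond punctures). His notes \cite{nor26} from August 2026 describe the supergeometric argument as heuristic, and ask for a proof that the two components have equal volume.

We approach these questions through an idea of Musiker, Ovenhouse and Zhang \cite{moz}, who computed the super $\lambda$-lengths of Penner--Zeitlin \cite{pz} as entries of products of elementary matrices along a graph. We use their matrices on triangulations which spiral around the curves of a pants decomposition. The product around a fan is explicit, and it shows that when a curve of length $\ell$ is pinched, at most two odd parameters blow up, each like $\ell^{-1/2}$. This singularity is integrable. Our main result (Theorem \ref{thm:main}) is that the Berezin volumes exist, agree on the even and odd components, and satisfy the Stanford--Witten recursion. It rests on the super McShane identity for all surfaces with geodesic boundary (Theorem \ref{thm:mcshane}). By a separate algebraic argument we prove the equality of even and odd parts for Norbury's classes (Theorem \ref{thm:chow}). It follows that the two definitions of volume agree on each component.

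Section \ref{sec:background} fixes conventions. In Section \ref{sec:connection} we build the connection, compute the volume form and state the main theorem. Section \ref{sec:estimates} contains the estimates, which are applied to the McShane identity in Section \ref{sec:mcshane} and to volumes in Section \ref{sec:proof}. Section \ref{sec:algebraic} treats intersection numbers.

\section{Background on Super Teichm\"uller Theory}\label{sec:background}

Let $\Lambda$ be a finitely generated real Grassmann algebra, and write $\bar x$ for the \emph{body} (constant term) of $x$. We use the matrix conventions of \cite{moz}. A \emph{vector} is a column $v=(v_1,v_2|v_3)$ with $v_1,v_2$ even and $v_3$ odd. Its \emph{affine coordinates} are $z=v_2/v_1$ and $\zeta=v_3/v_1$. The group $G(\Lambda)$ of $\Lambda$-points of $\osp(1|2)$ consists of the even matrices of Berezinian $1$ preserving
\[ \omega(v,v')=v_1v_2'-v_2v_1'+v_3v_3'. \]
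The bodies of these matrices form the subgroup $\SL_2(\R)$ of \emph{real} matrices. If $\omega(v,v')=1$, exactly one element of $G(\Lambda)$ has $v,v'$ as its first two columns \cite[\S7]{moz}.

\begin{definition}
For $\lambda,h,r$ even and $\psi$ odd, set
\[
E(\lambda)=\sm{0}{-\lambda}{0}{1/\lambda}{0}{0}{0}{0}{1},\qquad
N(h,\psi)=\sm{1}{0}{0}{h}{1}{-\psi}{\psi}{0}{1},
\]
and $\rho=\diag(-1,-1,1)$, $D(r)=\diag(e^{r/2},e^{-r/2},1)$. The matrix $A(h|\theta)$ of \cite{moz} is $N(h,\sqrt h\,\theta)$.
\end{definition}

The matrices $N$ form the stabilizer of the second basis vector $e_2$, and
\begin{equation}\label{eq:N}
N(h,\psi)N(h',\psi')=N(h+h'-\psi\psi',\ \psi+\psi').
\end{equation}
An element with hyperbolic body is conjugate to $D(\hl)$ or $\rho D(\hl)$, where the \emph{super length} $\hl$ has body $\ell>0$. Its supertrace is $t-1$, where $t=2s\cosh(\hl/2)$ and $s=1$ or $-1$ respectively.

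Let $\Sigma$ be an oriented surface of genus $g$ with boundary curves $\beta_1,\dots,\beta_n$, where $n\ge1$ and $2g-2+n>0$. A \emph{spin structure} is a lift to $\SL_2(\R)$ of the holonomy of a hyperbolic metric. A simple closed curve is \emph{Neveu--Schwarz} (NS) if $s=-1$ and \emph{Ramond} (R) if $s=1$. Every subsurface has an even number of R boundary curves. If all $\beta_i$ are NS, the \emph{parity} of the spin structure is the Arf invariant of the quadratic form which is $0$ on NS curves and $1$ on R curves. Parity is additive under cutting along NS curves, and it changes if we reglue along an R curve with the opposite sign. See \cite{nor26} for this material.

\begin{definition}
Fix $L\in(0,\infty)^n$ and a type (NS or R) for each $\beta_i$. The $\Lambda$-points of the \emph{super Teichm\"uller space} $\widehat{\mathcal T}(L)$ are the conjugacy classes of homomorphisms $\hat\phi\colon\pi_1\Sigma\to G(\Lambda)$ whose body $\phi$ is a lifted hyperbolic holonomy, and for which $\beta_i$ has the given type and has super length $L_i$.
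\end{definition}

This is a supermanifold of dimension $6g-6+2n\,|\,4g-4+2n$ with one component for each spin structure, divided by the involution which negates all odd coordinates. Everything we integrate is invariant under this involution, so we ignore it. We orient the hyperbolic plane so that, if a boundary holonomy is diagonal and attracts to $z=\infty$, then the limit set lies in $[0,\infty]$.

The cup product on parabolic cohomology with coefficients in $\mathfrak{osp}(1|2)$ defines the \emph{super Weil--Petersson form} $\Omega$. It is invariant under the mapping class group. Suitably normalized, it has the following properties for a simple closed curve $\gamma$.
\begin{enumerate}
\item[(G1)] $\Omega$ is closed.
\item[(G2)] The twist flow along $\gamma$ has Hamiltonian $\hl_\gamma$.
\item[(G3)] On tangent vectors annihilating $\hl_\gamma$, the form $\Omega$ is the pullback of the corresponding form for $\Sigma$ cut along $\gamma$.
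\end{enumerate}
For Lie groups with an invariant symmetric form these are standard \cite{gol84,gol86,ghjw}. They hold here because $G(\Lambda)$ is an ordinary Lie group, on whose Lie algebra we may compose $\str(XY)$ with any linear functional on $\Lambda$. (A generic functional gives a non-degenerate form when $\Lambda$ has an even number of generators.)

The Liouville density of $\Omega$ requires an orientation of the odd tangent spaces. To first order in the odd entries, $\osp(1|2)$ is the affine group $\SL_2(\R)\ltimes\R^2$, with the translation part in the third column. So the odd tangent space at $\phi$ is $H^1(\Sigma;\R^2_\phi)$.

\begin{definition}
The cellular cochain groups $C^i(\Sigma;\R^2_\phi)$ are sums of copies of the oriented plane $\R^2$, and $H^0=H^2=0$. We call the induced orientation of $H^1(\Sigma;\R^2_\phi)$ the \emph{cellular orientation}.
\end{definition}

This is the sign of the Reidemeister torsion. It depends on no choices, since the coefficients have even rank and determinant $1$.

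\begin{lemma}\label{lem:sign}
Cutting along $\gamma$ induces an isomorphism on $H^1$. It preserves the cellular orientation if $\gamma$ is NS, and reverses it if $\gamma$ is R.
\end{lemma}
\begin{proof}
The complex $C^*(\gamma;\R^2_\phi)$ is acyclic, with determinant $\det(1-\phi(\gamma))=2-\bar t$, whose sign is $-s$. Apply multiplicativity of torsion to the Mayer--Vietoris sequence. No further signs occur, because all dimensions are even.
\end{proof}

\section{A Flat Connection on a Pants Decomposition}\label{sec:connection}

Cut a pair of pants $P$ into two ideal triangles, each spiralling to all three cuffs in the direction of the boundary orientation. In the universal cover, every ideal vertex is the attracting point of a cuff holonomy, and so carries an eigenvector. For each triangle, scale its three vectors so that their pairings under $\omega$ are $\pm1$.

As in \cite[\S\S3,7]{moz}, draw a hexagon in each triangle, with a node for each pair consisting of a vertex $i$ and a side $ij$. Give this node the \emph{frame} in $G(\Lambda)$ with first columns $v_j/\omega(v_j,v_i)$ and $v_i$. Adjacent frames differ on the right by
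\begin{enumerate}
\item $E(\pm1)$, along a side;
\item $A(1|{\pm\theta})^{\pm1}$, around a corner, where $\theta$ is the $\mu$-invariant of the triangle;
\item $D(x)$ or $\rho D(x)$, across a side, where $x$ is the \emph{shear} of that side.
\end{enumerate}
Here the three vectors of a triangle are equivalent, up to signs, to $(0,1|0)$, $(1,0|0)$, $(1,1|\theta)$. Conversely, these matrices define a flat connection for all values of the shears and $\mu$-invariants. This is the connection of \cite{moz} written in shear coordinates, as in \cite{bou}. The holonomy of a cuff is triangular, so up to a sign convention its super length is the sum of the two adjacent shears. Hence the shears are linear functions of the three super lengths. These lengths and the two $\mu$-invariants $\theta_1,\theta_2$ are therefore coordinates for $P$. We order $\theta_1,\theta_2$ by the cellular orientation.

The corners at an ideal vertex form an infinite \emph{fan}, which we number towards the axis of the cuff. Rescale the frames of the fan so that they all use the vector of the $0$th corner. The $k$th corner then has the matrix $N(h_k,\psi_k)$, or its inverse for all $k$, where
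\begin{equation}\label{eq:fan}
\psi_k\in\{\pm\sqrt{h_k}\,\theta_1,\pm\sqrt{h_k}\,\theta_2\},\qquad
h_{k+2}=e^{-\hl}h_k,\qquad \psi_{k+2}=s\,e^{-\hl/2}\psi_k.
\end{equation}
By \eqref{eq:N} the frames converge as $k\to\infty$. The limit is the \emph{cuff frame}. Its first two columns are eigenvectors of the cuff holonomy.

Now let $\cP$ be a pants decomposition of $\Sigma$. The two cuff frames at $\gamma\in\cP$ list the eigenlines in opposite orders, so they differ by a matrix $E(\pm e^{\tau_\gamma/2})$. The signs record the spin structure, and varying $\tau_\gamma$ is the twist flow. Thus the $\hl_\gamma$, the $\tau_\gamma$ and the $\mu$-invariants are coordinates on each component of $\widehat{\mathcal T}(L)$. We call this the \emph{chart of $\cP$}.

\begin{prop}\label{prop:measure}
Up to a factor $c^{2g-2+n}$, where $c\ne0$ is a universal constant, the Liouville density for the cellular orientation is
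\[
d\mu=(-1)^{r}\prod_{\gamma\in\cP}d\hl_\gamma\,d\tau_\gamma\prod_P d\mu_P,
\qquad\text{where}\quad \int(a+a'\theta_1\theta_2)\,d\mu_P=-\frac{a'}{4\pi}
\]
and $r$ is the number of R curves in $\cP$. In particular, $d\mu$ does not depend on $\cP$.
\end{prop}
\begin{proof}
By (G2) and (G3), the Gram matrix of $\Omega$ in the order $(\hl,\theta,\tau)$ is block anti-triangular. Its outer blocks are $\pm1$, and its middle block is the sum of the forms $\Omega_P$ of the pants. In view of Lemma \ref{lem:sign}, it is enough to show that $\Omega_P$ is a universal multiple of $d\theta_1^2+d\theta_2^2$.

For fixed cuff lengths, $\Omega_P=q(d\theta)+\theta_1\theta_2\,q'(d\theta)$ with $q,q'$ quadratic forms. By (G1), $q'=0$. So we need only compute the cup product on $H^1(P;\R^2_\phi)$.

A class in this group is an affine action on $\R^2$. The stabilizer of each ideal vertex $i$ has a unique fixed point $p_i$. The cup square is twice the sum of the signed areas of $(p_i,p_j,p_k)$ over the two triangles. To first order, the odd entry of $v_i$ is $\omega(p_i,\bar v_i)$. So the vector $v_i$ records the line $p_i+\R\bar v_i$. Let $p_{ij}$ be the intersection of the $i$th and $j$th lines.

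Since $p_{ki},p_i,p_{ij}$ are collinear, the signed areas of $(p_i,p_j,p_k)$ and $(p_{ij},p_{jk},p_{ki})$ differ by the sum of those of $(p_i,p_{ij},p_j)$ over the three sides. These side terms cancel between the two triangles. Finally, the lines of $(0,1|0)$, $(1,0|0)$, $(1,1|\theta)$ bound a triangle of area $\theta^2/2$, with orientation determined by that of the ideal triangle. Hence, regarding $\theta_1,\theta_2$ as linear coordinates on $H^1$, the cup square is $\pm(\theta_1^2+\theta_2^2)$ with a universal sign.
\end{proof}

Let $f$ be an even function on $\widehat{\mathcal T}(L)$ which is invariant under the mapping class group and has compact support modulo that group. We write $\int f\,d\mu$ for the integral of $uf\,d\mu$, where the translates of $u$ form a partition of unity. This is independent of $u$ and of coordinates. For $(g,n)=(1,1)$ it includes the usual orbifold factor $1/2$.

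\begin{definition}\label{def:volume}
Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $\Phi_\epsilon=\prod_\gamma\chi(\hl_\gamma/\epsilon)$, where $\gamma$ runs over the non-peripheral simple closed geodesics, and
\[ W_{g,n}(L)=\lim_{\epsilon\to0}\ 2^{-g}\int\Phi_\epsilon\,d\mu. \]
If all $\beta_i$ are NS, we write $V^\ev_{g,n}$ and $-V^\od_{g,n}$ for the same limit taken over the even and the odd spin structures respectively.
\end{definition}

The minus sign is a choice of orientation for the odd component. We will see in Corollary \ref{cor:compare} that our signs and normalization match those of \cite{nor20}. Let
\[ H(x,b)=\frac1{4\pi}\Big(\sech\frac{x-b}4-\sech\frac{x+b}4\Big). \]

\begin{theorem}\label{thm:main}
The limits in Definition \ref{def:volume} exist and do not depend on $\chi$. Moreover:
\begin{itemize}
\item[(a)] $V^\ev_{g,n}(L)=V^\od_{g,n}(L)$.
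\item[(b)] $W_{g,n}(L)=0$ if some $\beta_i$ is Ramond.
\item[(c)] The sum $V=V^\ev+V^\od$ satisfies $V_{0,3}=0$ and $V_{1,1}=1/8$. In all other cases, with $K=\{2,\dots,n\}$ and unstable terms omitted,
\begin{align*}
L_1V_{g,n}(L)={}&\frac12\int_0^\infty\!\!\int_0^\infty xy\,H(x+y,L_1)\Big[V_{g-1,n+1}(x,y,L_K)\\
&\qquad+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=K}}V_{g_1,|I|+1}(x,L_I)V_{g_2,|J|+1}(y,L_J)\Big]dx\,dy\\
&+\frac12\sum_{j\in K}\int_0^\infty x\big[H(x,L_1+L_j)+H(x,L_1-L_j)\big]V_{g,n-1}(x,L_{K\setminus j})\,dx.
\end{align*}
\end{itemize}
\end{theorem}

\begin{remark}
All three statements were anticipated in \cite{sw}. We work with positive boundary lengths throughout. A Ramond boundary of positive length carries one more odd parameter than the Ramond punctures of \cite{an}, whose volumes do not vanish.
\end{remark}

\section{Estimates for Holonomy Matrices}\label{sec:estimates}

Fix $B>0$ and let $L$ range over a compact set. The letters $C,c$ will denote positive constants depending only on these data and on $g,n$. We work in the chart of $\cP$, at real values of the even coordinates, with $\ell_\gamma\le2B$ for all $\gamma\in\cP$. We take $\Lambda$ to be generated by the $m=4g-4+2n$ $\mu$-invariants. There is no lower bound on the $\ell_\gamma$, so we adapt the norm on $\Lambda$ to them.

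\begin{definition}\label{def:norm}
For each cuff of each pair of pants, use \eqref{eq:fan} to define
\[ \eta=\frac{\psi_0+\psi_1}{\sqrt{\ell\,(h_0+h_1)}}. \]
For $x\in\Lambda$, let $\|x\|$ be the least value of $\sum|a_I|$ over all expressions $x=\sum a_IM_I$, where the $a_I$ are real and the $M_I$ are monomials in the $\theta$'s and $\eta$'s.
\end{definition}

This norm is submultiplicative, and we extend it to matrices as the maximal row sum. Each $\eta$ is a combination of two $\theta$'s with coefficients at most $\ell^{-1/2}$. It occurs at most once in a non-zero monomial, and each $\gamma\in\cP$ has two $\eta$'s. Therefore
\begin{equation}\label{eq:berezin}
\Big|\int x\prod_Pd\mu_P\Big|\le C\,\|x\|\prod_{\gamma\in\cP}\ell_\gamma^{-1}.
\end{equation}

Let $\widetilde X\subset\mathbb H^2$ be the universal cover of the underlying hyperbolic surface. On each side of the triangulation, mark the midpoint of the projections of the two adjacent triangle centers. Join each center to the marked points of its three sides by geodesic \emph{legs}. The shears are bounded, so the legs have bounded length. They cut each triangle into three corner regions.

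For $x$ in a corner region, choose equivariantly one of the two frames $\mathsf G$ at that corner, and put $n_x=\mathsf G\bar{\mathsf G}^{-1}$. This does not change if $\mathsf G$ is multiplied on the right by a real matrix. On the axis of a cuff we use the cuff frame. The two sides of an axis give the same value, since $\tau_\gamma$ is real. Points on legs and sides are assigned equivariantly to an adjacent region. Then
\begin{equation}\label{eq:equiv}
n_{\gamma x}=\hat\phi(\gamma)\,n_x\,\phi(\gamma)^{-1}.
\end{equation}
Identify $\SL_2(\R)$ with the double cover of the unit tangent bundle of $\mathbb H^2$, so that $FD(r)$ moves along a geodesic towards the ideal point $Fe_1$. If $F$ lies over $x\in\widetilde X$, write $\hat F=n_xF$.

\begin{lemma}\label{lem:local}
If $F,F'$ lie over points $x,y$ at distance at most $1$, then $\|\hat F^{-1}\hat F'\|\le C$.
\end{lemma}
\begin{proof}
We must bound $F^{-1}n_x^{-1}n_yF$. The segment $xy$ meets boundedly many axes, by the collar lemma. It meets boundedly many legs, since the inscribed discs of the triangles are disjoint. So it suffices to treat the crossing of a leg, and a segment within one fan (including its axis).

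The frames on the two sides of a leg differ by a product of a few matrices $E(\pm1)$ and $A(1|{\pm\theta})^{\pm1}$. Their bodies lie at bounded distance from the leg. This settles the first case.

In the second case, rescale the vector at the fan center by a real number so that its horocycle passes through $x$. The $h_k$ are then the widths of the triangles along this horocycle. For the corners met by the segment we have $\sum h_k\le C$. Indeed, the first and last have bounded width, and the segment crosses the others completely. Let $N(h,\psi)$ be the product of the corner matrices between the frames at $x$ and $y$. Real matrices $N(a,0)$ commute with it, so $F^{-1}n_x^{-1}n_yF$ is conjugate to $N(h-\bar h,\psi)$ by a rotation.

Group the corners in pairs $(2j,2j+1)$. At most two are left over, and these contribute bounded factors. Put $w_j=h_{2j}+h_{2j+1}$. By \eqref{eq:N} and \eqref{eq:fan}, the $j$th pair has odd entry $\pm\sqrt{\ell w_j}\,\eta$, and the nilpotent part of its even entry has norm at most $w_j$. The numbers $\sqrt{w_j}$ form a geometric progression of ratio $e^{-\ell/2}$, so
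\[
\Big(\sum_j\sqrt{\ell w_j}\Big)^2\le \ell\coth(\ell/4)\sum_jw_j\le C.
\]
A second use of \eqref{eq:N} gives $\|\psi\|\le C$ and $\|h-\bar h\|\le C$.
\end{proof}

For vectors $v,v'$, let $v\wedge v'$ be the array of minors $v_iv_j'-v_i'v_j$.

\begin{lemma}\label{lem:long}
Let $F$ and $F'=FD(r)$ lie over $\widetilde X$, with $r\ge0$, and put $M=\hat F^{-1}\hat F'$. Then
\[
\|M\|\le C(1+r)^me^{r/2},\qquad \|Mv\wedge Mv'\|\le C(1+r)^me^{r/2}\,\|v\wedge v'\|.
\]
\end{lemma}
\begin{proof}
Divide the geodesic into at most $1+r$ steps of length $r_i\le1$. By Lemma \ref{lem:local}, $M=\prod_i(1+U_i)D(r_i)$, where $U_i$ has zero body and bounded norm. When we expand the product, every term with more than $m$ factors $U_i$ vanishes. There are at most $C(1+r)^m$ other terms, each of norm at most $Ce^{r/2}$. The same argument applies to the linear action on minors, because $D(r)$ multiplies each non-zero minor by $1$ or $e^{\pm r/2}$.
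\end{proof}

\begin{corollary}\label{cor:length}
A non-peripheral simple closed geodesic $\gamma\notin\cP$ satisfies $\ell_\gamma\ge c$ and $\|\hl_\gamma\|\le C(1+\ell_\gamma)^C$.
\end{corollary}
\begin{proof}
The curve crosses $\cP$, so the collar lemma gives $\ell_\gamma\ge c$. By \eqref{eq:equiv} and Lemma \ref{lem:long}, its supertrace has norm at most $C(1+\ell_\gamma)^me^{\ell_\gamma/2}$. The $k$th derivative of $\operatorname{arccosh}$ at $\cosh(\ell_\gamma/2)$ is $O(e^{-k\ell_\gamma/2})$ for $k\geq1$. Now apply Taylor's formula, which terminates.
\end{proof}

\begin{prop}\label{prop:holder}
Each point $\xi$ of the limit set has a lift $\hat\xi$, a vector defined up to scale, and the map $\xi\mapsto\hat\xi$ is equivariant. Conjugate $\hat\phi$ so that the cuff frame of $\beta_1$ is real and diagonal. Then for limit points $\xi,\xi'\in[1,e^{L_1}]$,
\[ \|\log z(\hat\xi)-\log z(\hat\xi')\|\le C\,|\log\xi-\log\xi'|^{1/3}. \]
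\end{prop}
\begin{proof}
Let $F_r=FD(r)$ be a ray in $\widetilde X$ ending at $\xi$, and put $M_r=\hat F^{-1}\hat F_r$. Call a vector $v$ \emph{tame} if $\|v\|\le C$ and $|\bar v_1|\ge c$. For such $v$, the entry $(M_rv)_1$ has body $e^{r/2}\bar v_1$. Expanding its inverse as a finite geometric series, we see that this inverse has norm at most $C(1+r)^Ce^{-r/2}$. A difference of affine coordinates is a minor divided by two first entries. So Lemma \ref{lem:long} gives:
\begin{itemize}
\item[$(*)$] If $v,v'$ are tame, the affine coordinates of $M_rv$ and $M_rv'$ differ by at most $Ce^{-r/3}$.
\end{itemize}
Apply $(*)$ to $e_1$ and $\hat F_r^{-1}\hat F_{r'}e_1$, for $r\le r'\le r+1$. It follows that $\hat F_re_1$ converges projectively to a point $\hat\xi$, whose affine coordinates in the frame $\hat F$ are bounded and have zero body.

Let $F'_r$ be a second ray, ending at $\xi'$, and suppose that $F_r^{-1}F_r'$ lies in a fixed small neighborhood of $\pm1$ for some $r$. By the last paragraph, $\hat\xi'$ has bounded affine coordinates with zero body in the frame $\hat F'_r$. By Lemma \ref{lem:local}, it is then represented by a tame vector in the frame $\hat F_r$. So by $(*)$, the points $\hat\xi$ and $\hat\xi'$ differ by at most $Ce^{-r/3}$ in the frame $\hat F$.

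For asymptotic rays, suitably parametrized, $r$ can be arbitrarily large. Hence $\hat\xi$ depends only on $\xi$, and equivariance follows from \eqref{eq:equiv}. For two rays leaving one point at a small angle $\delta$, we can take $e^{-r}=C\delta$. Finally, start the rays at the projection of $1$ to the axis of $\beta_1$. There $\hat F$ is real and bounded, and $\xi,\xi'$ stay away from $0$ and $\infty$. This gives the inequality for nearby points, and boundedness gives it for the rest.
\end{proof}

\begin{remark}\label{rmk:anypoint}
At a single point of $\widehat{\mathcal T}(L)$, over any $\Lambda$, we may instead put $n_x=1$ on a bounded fundamental domain and extend by \eqref{eq:equiv}. Lemma \ref{lem:local} then holds by compactness. So Proposition \ref{prop:holder} holds at every $\Lambda$-point, for any submultiplicative norm, with a constant depending on the point. The matrices of Section \ref{sec:connection} are what make the constant uniform, and integration will depend on this.
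\end{remark}

\section{The Super McShane Identity}\label{sec:mcshane}

Let $P$ be a pair of pants with cuffs $\beta_1,\gamma,\gamma'$ of super lengths $b,x,y$. Denote their signs by $s_0,s_1,s_2$ and the quantities $2s\cosh(\hl/2)$ by $t_0,t_1,t_2$. Note that $s_0s_1s_2=-1$. Normalize the holonomy of $\beta_1$ to be $g_0=\diag(a^{-1},a,1)$ with $a=s_0e^{b/2}$. Let $g_1$ be the holonomy of a lift of $\gamma$ joined to the axis of $g_0$ by a seam, so that $(g_0g_1)^{-1}$ represents $\gamma'$. Let $v=(1,z|\zeta)$ and $v'=(1,z'|\zeta')$ be the attracting and repelling eigenvectors of $g_1$. We call $S_\gamma=\log(z'/z)$ the \emph{shadow} of $\gamma$. Its body is the length of the projection of the lifted geodesic to the axis of $g_0$.

The following calculation goes back, in other coordinates, to \cite{sw}.

\begin{lemma}\label{lem:shadow}
Put $A_\pm=\cosh\frac y2+\cosh\frac{x\pm b}2$. Then $S_\gamma=\log(A_+/A_-)+k(b,x,y)\,\theta_1\theta_2$, where
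\[
k(b,x,y)=(2+t_2-t_0-t_1)\,\frac{\sinh\frac b2\sinh\frac x2}{A_+A_-}\sqrt{\frac{2-t_2}{(2-t_0)(2-t_1)}}.
\]
If all three cuffs are NS, then $k=2\pi\big(H(x+y,b)+H(x-y,b)\big)$.
\end{lemma}
\begin{proof}
This is an identity of functions of $(b,x,y|\theta_1,\theta_2)$, so we may take the lengths to be real. Let $d=s_1e^{x/2}$ and $\Delta=\omega(v,v')=z'-z+\zeta\zeta'$. Then
\[ g_1=1+\frac{d-1}{\Delta}\,v\,\omega(\,\cdot\,,v')+\frac{d^{-1}-1}{\Delta}\,v'\,\omega(v,\,\cdot\,). \]
Taking the supertrace of $g_0g_1$ gives
\[ (t_2-t_0)\Delta=(d-1)\,\omega(g_0v,v')+(d^{-1}-1)\,\omega(v,g_0v'), \]
which expands to
\begin{equation}\label{eq:trace}
2s_2\,(A_-z'-A_+z)=(t_0+t_1-t_2-2)\,\zeta\zeta'.
\end{equation}

To express $\zeta\zeta'$ through $\theta_1\theta_2$, it is enough to work to first order in the odd variables. In this paragraph $g_0,g_1$ denote the linear parts of the affine action. The two generators have fixed points $0$ and $p=(p_1,p_2)$, say. Then $\zeta=p_1z-p_2$ and $\zeta'=p_1z'-p_2$, so $\zeta\zeta'=(z'-z)p_1p_2$. The third vertices of the two triangles have fixed points $p'=(1-g_1g_0)^{-1}(1-g_1)p$ and $g_0p'$. By the proof of Proposition \ref{prop:measure}, the quadratic form $\theta_1^2+\theta_2^2$ equals $\pm\omega(p,Mp)$, where
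\[ M=(g_0-1)(1-g_1g_0)^{-1}(1-g_1). \]
The matrix $M^{-1}=1-(1-g_0)^{-1}-(1-g_1)^{-1}$ has trace zero, and hence so does $M$. The form therefore has determinant $\det M=(2-t_0)(2-t_1)/(2-t_2)$. The class of $p$ is the cocycle with values $(0,(1-g_1)p)$ on the generators, taken modulo the coboundaries $((1-g_0)w,(1-g_1)w)$. So the cellular orientation of $(p_1,p_2)$ is the sign of $(2-t_0)(2-t_1)$, which is $-s_2$. Thus
\[ \theta_1\theta_2=-s_2\sqrt{\det M}\;p_1p_2. \]
Substitute this in \eqref{eq:trace}, and use $A_+-A_-=2\sinh\frac b2\sinh\frac x2$, to get the first claim.

In the NS case, $2-t=4\cosh^2(\ell/4)$ for each cuff. Put $\sigma_\pm=\sinh\frac{x\pm y}4$ and $q=\cosh^2\frac b4$. Then $A_+A_-=4(q+\sigma_+^2)(q+\sigma_-^2)$, and
\[
k=\sinh\tfrac b4\;\frac{(\sigma_++\sigma_-)(q+\sigma_+\sigma_-)}{(q+\sigma_+^2)(q+\sigma_-^2)}
=\sum_\pm\frac{\sigma_\pm\sinh\frac b4}{q+\sigma_\pm^2}
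=2\pi\sum_\pm H(x\pm y,b).\qedhere
\]
\end{proof}

For a pair of pants $P\subset\Sigma$ having $\beta_1$ as a cuff, define
\[ G_P=L_1-\sum_{\gamma}S_\gamma, \]
where $\gamma$ runs over the one or two cuffs of $P$ which are interior to $\Sigma$. Let $\ell_P$ be the total length of these cuffs.

\begin{theorem}\label{thm:mcshane}
Let $(g,n)\ne(0,3)$. At every $\Lambda$-point of $\widehat{\mathcal T}(L)$, for every spin structure,
\[ L_1=\sum_PG_P, \]
where $P$ runs over the isotopy classes of embedded pairs of pants with cuff $\beta_1$. The sum converges absolutely. In the setting of Section \ref{sec:estimates} we have the uniform bound $\|G_P\|\le Ce^{-\ell_P/6}$.
\end{theorem}
\begin{proof}
Parametrize the axis of $\beta_1$ by $\log\xi$, where $\xi$ is the endpoint of the perpendicular ray. For each $P$, remove from $\beta_1$ the projections of the interior cuffs. One or two open intervals remain, which we call \emph{gaps}. Mirzakhani's identity \cite[\S4]{mir07} says that the gaps of all $P$ are disjoint and have full measure. The gaps of $P$ have length at most $Ce^{-\ell_P/2}$.

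Choose the normalization so that $1$ is an endpoint of a gap, and put $f(\xi)=\log z(\hat\xi)$. Endpoints of gaps are fixed points of cuff holonomies, and by equivariance they lift to the corresponding eigenvectors. So $G_P$ is the sum of the increments of $f$ across the gaps of $P$, and $f(e^{L_1})-f(1)=L_1$. Proposition \ref{prop:holder} and Remark \ref{rmk:anypoint} give the bound on $G_P$. The number of $P$ with $\ell_P\le R$ grows polynomially in $R$ \cite{mir08}. Hence the gap lengths $a_1,a_2,\dots$ satisfy $\sum a_i^{1/3}<\infty$, and the series converges absolutely.

Now remove the first $N$ gaps. Each remaining interval has length equal to the sum of the gaps which it contains. Since $a\mapsto a^{1/3}$ is subadditive, the increments of $f$ across the remaining intervals have total norm at most $C\sum_{i>N}a_i^{1/3}$. This tends to $0$.
\end{proof}

\begin{remark}
The use of a H\"older boundary map to transport a McShane identity is familiar from higher Teichm\"uller theory \cite{lm}. Infinite products of corner matrices across a lamination are used in \cite{bon}.
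\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Convergence}
Let $B$ be a Bers constant, so that every surface under consideration has a pants decomposition with all lengths at most $B$. Define $u_\cP$ by dividing $\prod_{\gamma\in\cP}(1-\chi(\hl_\gamma/B))$ by the sum of these products over all pants decompositions. The denominator has body at least $1$. It has boundedly many non-zero terms, since the number of simple closed geodesics of length at most $2B$ is uniformly bounded \cite{bus}. By Corollary \ref{cor:length}, $\|u_\cP\|\le C$ in the chart of $\cP$.

A Dehn twist along $\gamma\in\cP$ shifts $\tau_\gamma$ by $\hl_\gamma$, permutes the spin structures, and changes the signs of some $\theta$'s. It does not mix even and odd coordinates, so we may integrate over a fundamental domain for these twists. For $f$ invariant and compactly supported we obtain
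\begin{equation}\label{eq:charts}
\int f\,d\mu=\sum_{[\cP]}c_\cP\sum_{\text{spin}}\ \int_{0<\ell_\gamma\le2B,\ 0\le\tau_\gamma\le\ell_\gamma}u_\cP f\,d\mu.
\end{equation}
Here $[\cP]$ runs over the finitely many types of pants decomposition, and $1/c_\cP$ is the index of the twist subgroup in the stabilizer of $\cP$. By \eqref{eq:berezin}, the right side converges absolutely for $f=1$. Call its value $I$.

\begin{lemma}\label{lem:dct}
Let $f_j$ be invariant, even and compactly supported. Suppose that on each region in \eqref{eq:charts} the $f_j$ converge pointwise to a real constant $a$, and that $\|f_j\|\le C\prod_{\gamma\in\cP}\ell_\gamma^{c-1}$. Then $\int f_j\,d\mu\to aI$. The same holds over the even and the odd spin structures separately.
\end{lemma}
\begin{proof}
By \eqref{eq:berezin}, the Berezin integrals of $u_\cP f_j$ are bounded by $C\prod\ell_\gamma^{c-2}$. This is integrable, because $\tau_\gamma$ ranges over an interval of length $\ell_\gamma$. Apply dominated convergence.
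\end{proof}

For small $\epsilon$, Corollary \ref{cor:length} shows that only the curves of $\cP$ contribute to $\Phi_\epsilon$ on the region of $\cP$. So there $\Phi_\epsilon$ is real, lies in $[0,1]$, and tends to $1$. Hence the limits in Definition \ref{def:volume} exist and are independent of $\chi$, with $W_{g,n}=2^{-g}I$. The integrals $\int\Phi_\epsilon\,d\mu$ are also bounded locally uniformly in $L$.

\subsection{Unfolding}
Put $\chi_\delta(x)=\chi(x/\delta)(1-\chi(\delta x))$, and consider
\[
f_{\epsilon,\delta}=\sum_PG_P\,\Phi_\epsilon^{\Sigma\setminus P}\prod_{\gamma}\chi_\delta(\hl_\gamma),
\]
where $\gamma$ runs over the interior curves bounding $P$, and $\Phi_\epsilon^{\Sigma\setminus P}$ is the cutoff function of the complement. The sum is locally finite, and its support is compact modulo the mapping class group.

\begin{prop}\label{prop:unfold}
As $\epsilon,\delta\to0$, we have $2^{-g}\int f_{\epsilon,\delta}\,d\mu\to L_1W_{g,n}$. The same holds over the even and the odd spin structures separately.
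\end{prop}
\begin{proof}
Work on the region of $\cP$. By Theorem \ref{thm:mcshane} and Corollary \ref{cor:length}, the term of $P$ has norm at most $Ce^{-\ell_P/7}$, and $f_{\epsilon,\delta}\to L_1$ pointwise. It remains to bound $\sum_Pe^{-\ell_P/7}$.

The pants $P$ is determined by its boundary multicurve. Let $(m_\gamma,k_\gamma)_{\gamma\in\cP}$ be the Dehn--Thurston intersection and twist numbers of this multicurve, with twists measured relative to the given metric. By \cite[Proposition 3.5]{mir08}, applied to the double of the surface,
\[ \ell_P\ge c\sum_{\gamma\in\cP}\big(m_\gamma\log(1+1/\ell_\gamma)+|k_\gamma|\,\ell_\gamma\big). \]
If $m_\gamma=0$, then $k_\gamma$ counts copies of $\gamma$, so it is at most $2$. Therefore
\[
\sum_Pe^{-\ell_P/7}\le\prod_{\gamma\in\cP}\Big(3+\sum_{m\ge1}\sum_{k\in\mathbb Z}(1+1/\ell_\gamma)^{-cm}e^{-c|k|\ell_\gamma}\Big)\le C\prod_{\gamma\in\cP}\ell_\gamma^{c-1}
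\]
with $0<c\le1$, and Lemma \ref{lem:dct} applies.
\end{proof}

Each term of $f_{\epsilon,\delta}$ has compact support modulo the stabilizer of $P$. We may therefore unfold the integral as in \cite{mir07}, and compute each term in a chart containing $\partial P$, without boundary terms. By Proposition \ref{prop:measure} the density factors. The twist along a cuff of length $x$ contributes $x$, and the odd coordinates of $P$ contribute $K_P=\int G_P\,d\mu_P$.

Suppose that $(g,n)\ne(0,3),(1,1)$. Once the types of the cuffs are fixed, restriction of spin structures to $\Sigma\setminus P$ is two-to-one if the total genus drops, and bijective otherwise. This is absorbed by the factor $2^{-g}$. Letting $\epsilon\to0$ first, by bounded convergence, we get
\begin{equation}\label{eq:rec}
L_1W_{g,n}=\lim_{\delta\to0}\sum_{[P]}\sum_{\text{types}}(-1)^{r}c_P\int K_P\;W(\Sigma\setminus P)\prod_ix_i\,\chi_\delta(x_i)\,dx_i.
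\end{equation}
Here the $x_i$ are the lengths of the interior cuffs, $r$ is the number of them which are R, and $W(\Sigma\setminus P)$ is a product over components. The symmetry factors are those of Mirzakhani: $c_P=1$ for one interior cuff, and $c_P=1/2$ for two, summed as an ordered pair.

If all cuffs of $P$ are NS, Lemma \ref{lem:shadow} gives
\begin{equation}\label{eq:kernels}
K_P=H(x+y,L_1)\qquad\text{or}\qquad K_P=\tfrac12\big(H(x,L_1+L_j)+H(x,L_1-L_j)\big),
\end{equation}
according as the other two cuffs have lengths $x,y$ or $x,L_j$. For the first formula we used that $H$ is odd in its first argument. For the second we regrouped the four $\sech$ terms.

\subsection{The One-Holed Torus}
Let $(g,n)=(1,1)$, and let $P$ be the complement of a curve $\gamma$ of length $x$. Here $t_1=t_2$, so the formula for $k$ in Lemma \ref{lem:shadow} does not depend on the type of $\gamma$. Hence $K_P=H(2x,L_1)$ for all four spin structures. Since $\int_0^\infty xH(x,b)\,dx=b$, each of them contributes
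\[ \pm\frac12\cdot\frac12\int_0^\infty xH(2x,L_1)\,dx=\pm\frac{L_1}{16} \]
to $L_1W_{1,1}$. The two factors $1/2$ are $2^{-g}$ and the orbifold factor. The sign is $+$ if $\gamma$ is NS and $-$ if $\gamma$ is R. The two spin structures with $\gamma$ NS are even. Of the two with $\gamma$ R, one is even and one is odd. Thus
\[ V^\ev_{1,1}=\frac{1+1-1}{16}=\frac1{16},\qquad V^\od_{1,1}=\frac1{16},\qquad W_{1,1}=0. \]

\subsection{General Surfaces}
For a pair of pants, $\int1\,d\mu_P=0$, so $W_{0,3}=0$ for all boundary types. By \eqref{eq:rec} and induction on $2g-2+n$, we get $W_{g,n}=0$ for all $g,n$ and all boundary types. This proves (a) and (b).

For (c), repeat the unfolding with the odd spin structures weighted by $-1$. Since all $\beta_i$ are NS, an R cuff can occur only when $P$ has two interior cuffs, both R, and $\Sigma\setminus P$ is connected. In that case the two spin structures with a given restriction to $\Sigma\setminus P$ have opposite parities, and their contributions cancel. In all other cases the cuffs are NS and parity is additive. So \eqref{eq:rec} holds with $V$ in place of $W$ and with NS cuffs only. By induction the volumes on the right are polynomials, since the odd moments $\int_0^\infty x^{2k+1}H(x,b)\,dx$ are odd polynomials in $b$. We can therefore let $\delta\to0$ under the integral sign, and \eqref{eq:kernels} gives (c). \qed

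\section{Algebro-Geometric Interpretation}\label{sec:algebraic}

We now turn to Norbury's definition of the volumes. Let $p\colon\Mbar^{\mathrm{spin}}_{g,n}\to\Mbar_{g,n}$ be the moduli space of stable spin curves with NS markings. It carries a bundle $\mathcal E$ of rank $2g-2+n$, dual to Norbury's $E_{g,n}$. The fiber of $\mathcal E$ at a smooth curve with markings $Z$ and theta characteristic $\vartheta$ is $H^0(\vartheta^3(Z))$. Norbury's class is
\[ \Theta_{g,n}=2^{g-1+n}p_*c_{2g-2+n}(\mathcal E)=\Theta^\ev_{g,n}+\Theta^\od_{g,n}, \]
where the summands come from the two components. His Euler form extends over the compactification \cite{nor20}, so his volume of a component is
\begin{equation}\label{eq:norbury}
\int_{\Mbar_{g,n}}\Theta^{\ev/\od}_{g,n}\exp\Big(2\pi^2\kappa_1+\frac12\sum_iL_i^2\psi_i\Big).
\end{equation}
Theorem \ref{thm:main}(a) suggests the following statement. Its proof is independent of the previous sections.

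\begin{theorem}\label{thm:chow}
$\Theta^\ev_{g,n}=\Theta^\od_{g,n}$ in the rational Chow ring of $\Mbar_{g,n}$.
\end{theorem}
\begin{proof}
For $g=0$ both classes vanish for dimension reasons, so let $g\ge1$. Write $p^\pm_*$ for the pushforward with sign $-1$ on the odd component. We first compute $p_*^\pm c(\mathcal E)$, following the treatment of signed Chiodo classes by Giacchetto, Kramer and Lewa\'nski \cite{gkl}.

Let $\mathbb E$ be the Hodge bundle. For $k\geq1$, Chiodo's formula \cite{chi} for $\ch_k(\mathcal E)$ has the shape of Mumford's formula for $\ch_k(\mathbb E)$. The Bernoulli number $B_{k+1}$ is replaced by $B_{k+1}(3/2)$ in the $\kappa_k$ term, by $B_{k+1}(1/2)$ at the markings and NS nodes, and by $B_{k+1}(0)$ at R nodes. Exponentiating expresses $p_*c(\mathcal E)$ as a sum over stable graphs $\Gamma$ with edges labelled NS or R. Each graph is weighted by the degree $2^{2g-1-h^1(\Gamma)}$ \cite[Corollary 4]{jppz}. For $p^\pm_*$ we must use signed degrees instead.

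If $\Gamma$ has an R edge, changing the gluing at that node changes the parity \cite{cor}, so the signed degree is $0$. If all edges are NS, parity is additive over the vertices. A vertex of genus $g_v$ has $2^{2g_v}$ theta characteristics, and their signed count is $2^{g_v}$. Since $\sum g_v=g-h^1(\Gamma)$, the signed degree is $2^{g-1}$ for every such $\Gamma$. The graph sum is therefore again an exponential. We have
\[ B_{k+1}(\tfrac12)=(2^{-k}-1)B_{k+1},\qquad B_{k+1}(\tfrac32)=B_{k+1}(\tfrac12)+(k+1)2^{-k}. \]
So $2^{1-g}p^\pm_*c(\mathcal E)$ is the total Chern class determined by the Chern characters
\[ (2^{-k}-1)\ch_k(\mathbb E)+2^{-k}\kappa_k/k!. \]

Let $Q$ be the bundle of quadratic differentials with at most simple poles at the markings. It has rank $d=3g-3+n$, and $\ch_k(Q)=\ch_k(\mathbb E)+\kappa_k/k!$ by the same formula of Chiodo. The expression above is thus $2^{-k}\ch_k(Q)-\ch_k(\mathbb E)$. Writing $s(\mathbb E)=c(\mathbb E)^{-1}$, we obtain
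\begin{equation}\label{eq:segre}
p^\pm_*c_{2g-2+n}(\mathcal E)=2^{g-1}\sum_i2^{-i}c_i(Q)\,s_{2g-2+n-i}(\mathbb E).
\end{equation}

On a stable curve, a non-zero section of the dualizing sheaf has non-zero square. So on the bundle $\mathbb P(\mathbb E)$ of lines in $\mathbb E$, squaring gives a nowhere vanishing section of $Q\otimes\mathcal O(2)$. With $h=c_1(\mathcal O(1))$, this implies $\sum_ic_i(Q)(2h)^{d-i}=0$. The class $h^{g-1+j}$ pushes forward to $s_j(\mathbb E)$, and $d-(g-1)=2g-2+n$. Hence the right side of \eqref{eq:segre} vanishes.
\end{proof}

\begin{corollary}\label{cor:compare}
The two volumes \eqref{eq:norbury} are equal to each other, and to the Berezin volumes $V^\ev_{g,n}(L)$ and $V^\od_{g,n}(L)$.
\end{corollary}
\begin{proof}
By Norbury's theorem \cite{nor20}, the sum of the two volumes \eqref{eq:norbury} satisfies the recursion and initial conditions of Theorem \ref{thm:main}(c). It therefore equals $V_{g,n}$. By Theorems \ref{thm:main}(a) and \ref{thm:chow}, all four quantities equal $V_{g,n}/2$.
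\end{proof}

\end{document}
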